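# Bandwidth, Pathwidth and Directed Feedback Vertex Set in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give randomized algorithms running in time $2^{O(n(\log\log n)^4/\sqrt{\log n})}=2^{o(n)}$ and polynomial space for Bandwidth, Pathwidth and Directed Feedback Vertex Set on arbitrary $n$-vertex graphs. The same bound holds for scheduling $n$ unit jobs with precedence constraints on any number of machines. The previous bounds were exponential; for Bandwidth the record was $O(4.383^n)$.

The only external ingredient is the tensor contraction theorem behind the recent refutation of the Exponential Time Hypothesis. That theorem saves a factor $\sqrt{\log n}$ in the exponent, whereas an ordering takes $\Theta(n\log n)$ bits. We close this gap by developing the spanning-tree encoding from Cygan's algorithm for Connected Vertex Cover.

## 1. Introduction

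### 1.1 Previous results

The *bandwidth* of a graph is the least $b$ for which its vertices can be ordered with adjacent vertices at most $b$ places apart. Feige and Kilian computed it in time $O^*(10^n)$ [5]. Cygan and Pilipczuk improved this to $O^*(5^n)$ [2] and then to the bounds below, which are still the ones listed in [6] in September 2026. The table gives the best bounds I know for general instances.

| Problem | Previous bound |
|---|---|
| Bandwidth | $O(4.383^n)$ [3]; $O(9.363^n)$ in polynomial space [4] |
| Pathwidth, directed pathwidth | $O(1.89^n)$ [7] |
| Directed Feedback Vertex Set | $O^*(1.9977^n)$ [8] |
| Makespan of unit jobs with precedence constraints | $c^n$ with $1.99<c<2$; $2^{o(n)}$ for $o(n)$ machines [9] |

In October 2026, two preprints [10, 11] gave $2^{o(n)}$-time algorithms for 3-SAT, refuting the Exponential Time Hypothesis (ETH). Subexponential algorithms followed for domination and connectivity problems [15], Hamiltonicity and Set Cover with bounded sets [13, 16], and undirected $k$-Path [12]. To my knowledge, none was known for the problems in the table.

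### 1.2 New results

Logarithms are binary, and $\lambda=\log\log n$.

**Theorem 1.** Each of the following can be computed by a bounded-error randomized algorithm in time $2^{O(n\lambda^4/\sqrt{\log n})}$ and polynomial space:

1. the bandwidth of an $n$-vertex graph;
2. the minimum size of a feedback vertex set of an $n$-vertex digraph;
3. the pathwidth and the minimum interval completion size of an $n$-vertex graph, and the directed pathwidth of an $n$-vertex digraph;
4. the minimum makespan of $n$ unit jobs with precedence constraints, where the number of identical machines is part of the input.

All four follow from one general result. Fix a constant $c$. An instance of **Constrained Ordering** consists of:

- a length $n$;
- a loopless digraph $D$ on a set $V$ of at most $n\log^c n$ vertices, with 2-cycles allowed;
- labels $\sigma:V\to\Sigma$, where $|\Sigma|\le\log^c n$;
- an interval $I(x)\subseteq[n]=\{1,\dots,n\}$ for each $x\in V$;
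- a nondeterministic finite automaton $\mathcal A$ over $\Sigma$ with at most $n^c$ states.

A *solution* is a sequence $x_1,\dots,x_n$ of distinct vertices such that $i\in I(x_i)$ for all $i$, there is no arc $x_j\to x_i$ with $i<j$, and $\mathcal A$ accepts $\sigma(x_1)\cdots\sigma(x_n)$. This extends topological sorting under regular constraints [17] by letting the solution select its vertices.

**Theorem 2.** Constrained Ordering can be decided in time $2^{O(n\lambda^4/\sqrt{\log n})}$ and polynomial space, with error probability $2^{-\Omega(n)}$.

### 1.3 The external theorem

A *tensor network* is a multigraph whose edges, called *wires*, carry one bit each. Every node has a table that maps the bits on its wires to a ring element. The *value* of the network is the sum, over all assignments of bits, of the product of the table entries.

**Contraction Theorem** (OpenAI [10, Theorem D.1]). Consider a bipartite tensor network over $\mathbb Z/2^P\mathbb Z$ with $O(N)$ nodes, $O(N)$ wires, $P=O(N)$, and maximum degree at most $\lceil N^{9/10}\rceil$. Suppose it has a description of length $N^{O(1)}$ from which a fixed procedure computes any table entry in time $2^{O(N^{9/10})}$ and polynomial space. Then its value can be computed deterministically in time $2^{O(N/\sqrt{\log N})}$ and polynomial space.

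I use this theorem as restated in [12, §3.4] and, for the space bound, in [13, Theorem A.1] and [14, §2]. It comes from a recent preprint, and I have not reverified its proof. Theorems 1 and 2 depend on it; everything else is proved here. Some such ingredient is necessary, because Directed Feedback Vertex Set contains Vertex Cover, so Theorem 1 itself contradicts randomized ETH.

### 1.4 The idea

The key lemma of Cygan [1] says that in a connected graph $G$ on $k$ vertices, the sum of $2^{\#\text{components of }G[X]}$ over all vertex covers $X$ is at most $3\cdot2^{k-1}$. The proof regards a choice for each component as a vertex labelling, and writes the labelling down along a spanning tree. Only the root pays the full price, since every other vertex is described relative to its parent. Cygan credits this device in part to earlier work on Bandwidth, where it encodes only a coarse assignment of vertices to segments [2].

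We apply it to the entire ordering, at all scales at once. The proof has four steps.

1. We reduce to digraphs of polylogarithmic degree (Section 2).
2. We consider the components induced on all dyadic intervals of positions. Spanning-tree encoding of these components gives a certificate of $O(n\lambda)$ bits, made of short walks (Section 3).
3. We express the validity of a certificate by a truncated inclusion–exclusion sum (Section 4).
4. We evaluate the sum by a network with $O(n\lambda^4)$ wires (Sections 5 and 6). Relative encoding is used again here: a walk is delivered to its vertices while paying for a full address only once.

Throughout, $n$ is sufficiently large, constants may depend on $c$, and "polylog" means $\log^{O(1)}n$. We may assume that $n$ is a power of two. To arrange this, append positions filled by isolated dummy vertices with singleton intervals and a new letter, and adjust $\mathcal A$ and $c$. Put $M=\lceil n\log^c n\rceil$.

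## 2. Sparsification

Call an arc $x\to y$ *open* if $I(x)$ and $I(y)$ are nonempty and $\min I(y)\le\max I(x)$. Otherwise it is *closed*. A sequence that respects the intervals cannot violate a closed arc. Shrinking intervals never opens a closed arc.

The following branching argument is in the style of Kleitman and Winston [18].

**Lemma 3.** In time $2^{O(n/\log n)}$ and polynomial space, one can enumerate instances with digraphs of polylog maximum degree such that the input has a solution if and only if one of them does.

*Proof.* Let $\Delta=\lceil (M/n)\log^2n\rceil$. Suppose there are $m>\Delta M$ open arcs. For a vertex $x$, let $\mathrm{gain}(x)$ be the number of open arcs $x'\to y$ such that $x\to y$ is also an open arc and $\max I(x')\le\max I(x)$. If $y$ has $d_y$ open incoming arcs, then
$$\sum_x\mathrm{gain}(x)\ge\sum_y d_y^2/2\ge m^2/(2M).$$
Choose $x$ with $\mathrm{gain}(x)\ge m^2/(2M^2)$, and let $p=\max I(x)$. Branch on whether $x$ occupies position $p$.

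- **No:** remove $p$ from $I(x)$.
- **Yes:** remove $\{1,\dots,p\}$ from $I(y)$ for every out-neighbour $y$ of $x$.

Every solution survives in one of the branches. Repeat until at most $\Delta M$ arcs are open.

A Yes step closes all arcs counted by $\mathrm{gain}(x)$. The new number $m'$ of open arcs is therefore zero or satisfies
$$\frac1{m'}-\frac1m\ge\frac{m-m'}{m^2}\ge\frac1{2M^2}.$$
So a root-to-leaf path has at most $2M/\Delta+1=O(n/\log^2n)$ Yes steps. It has at most $Mn$ No steps. Hence there are $2^{O(n/\log n)}$ leaves.

At a leaf, at most $2M/\Delta=O(n/\log^2 n)$ vertices meet more than $\Delta^2$ open arcs. For each such vertex $x$, guess its position or guess that it is unused. If it is unused, empty $I(x)$. If its position is $p$, intersect $I(x)$ with $\{p\}$, restrict its in-neighbours to positions below $p$, and restrict its out-neighbours to positions above $p$. This closes all arcs at $x$. There are $2^{O(n/\log n)}$ guesses in total.

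Finally, delete all closed arcs and all vertices with empty intervals. The maximum degree is now at most $\Delta^2$. No step creates a new solution. ∎

### Fixed objects

From now on, fix one instance produced by Lemma 3. Let $H$ be the undirected graph underlying $D$.

**Blocks and slabs.** A *block of level $\ell$* is an interval $\{a2^\ell+1,\dots,(a+1)2^\ell\}\subseteq[n]$, where $a$ is an integer. Write $B^\uparrow$ for the block of twice the size containing $B$, and set $[n]^\uparrow=[n]$.

Let $K$ be the power of two in $(n^{1/5}/2,n^{1/5}]$. The blocks $J_1,\dots,J_K$ of size $n/K$, from left to right, are the *slabs*. A block is *fine* if it is smaller than a slab, and *coarse* otherwise.

**The graph $H^+$.** List the pairs $(x,p)$ in which $p$ is an endpoint of $I(x)$, sorted by $p$. This *endpoint list* has length at most $2M$. Let $d=\lceil 2M\log n/n\rceil$. Obtain $H^+$ from $H$ by joining $x$ and $x'$ whenever they have pairs at most $d$ places apart in the list.

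**Tokens and the graph $\Gamma$.** Let $n_0$, with $n\le n_0\le n\cdot\mathrm{polylog}$, bound the number of pairs $(e,\ell)$ where $e$ is an arc of $D$ and $0\le\ell\le\log n$. Put $Q=\lceil n_0\log n/n\rceil$. A *token* is a triple $(e,\ell,z)$ with $z\in[Q]$. Let $\mathcal T$ be the set of tokens.

The graph $\Gamma$ has vertex set $U=V\cup\mathcal T$. It consists of $H^+$ and of edges joining each token $(e,\ell,z)$ to both ends of $e$. It has $n\cdot\mathrm{polylog}$ vertices and polylog maximum degree.

**Walk length.** A *$k$-walk* is a sequence of $k$ vertices in which consecutive vertices are equal or adjacent. Choose a polylog integer $\Lambda\ge\max(\log n,|\Sigma|+1)$ that is at least three times the size of every closed neighbourhood in $\Gamma$. Let $R$ be the largest power of two with
$$\Lambda^R\le n^{1/100}.$$
Put $r=R/4$. Then $R=\Theta(\log n/\lambda)$, and there are at most $n^{1/100}$ words over $\Sigma$ of length at most $r$.

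## 3. Short certificates

### 3.1 Groups and pieces

A *group* $g$ consists of a block $B_g$ and a sequence $y_1,\dots,y_k$ of distinct vertices, where $1\le k\le r$. We require that $B_g\subseteq I(y_i)$ for all $i$, and that there is no arc $y_j\to y_i$ with $i<j$. The *type* of $g$ is the pair $(B_g,\sigma(y_1)\cdots\sigma(y_k))$. A group is fine or coarse according to its block.

Consider a multiset of (block, word) pairs and an interval $J$. A *placement* in $J$ is a bijection from all their letter occurrences to $J$ that puts the letters of each word inside its block, in their given order. Reading $J$ from left to right then spells a word.

A multiset of groups is *valid* if the following hold.

- **(V1)** Its types have a placement in $[n]$ spelling a word accepted by $\mathcal A$.
- **(V2)** Its groups are pairwise vertex-disjoint.
- **(V3)** Whenever an arc goes from a group $g$ to a different group $g'$, we have $\max B_g<\min B_{g'}$.

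A valid multiset gives a solution: put each vertex where the placement puts its letter. Intervals and arcs inside groups are respected by the definition of a group. Arcs between groups are respected by (V3).

A *piece* consists of an $R$-walk in $H^+$, a position $p\in[n]$, and a set of vertex-disjoint groups whose vertices lie on the walk. For each of these groups $g$, the block $B_g^\uparrow$ must contain $p$ or an endpoint of $I(v)$ for some $v$ on the walk. Let $\mathcal P$ be the set of all pieces.

There are at most $M\Lambda^Rn$ choices for the walk and $p$. The vertex sequences of the groups can be chosen in $R^{O(R)}$ ways. Each of the at most $R$ groups has $O(R\log n)$ possible blocks. Thus $|\mathcal P|=n^{O(1)}$, and $\mathcal P$ can be listed in polynomial time.

**Lemma 4 (spanning-tree encoding).** If a solution exists, then there are at most $t=\lfloor5n/r\rfloor$ pieces whose groups together form a valid multiset. Moreover, these pieces can be assigned to slabs so that each slab receives at most $2n/K$ pieces, and the block of every fine group lies in the slab receiving its piece.

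*Proof.* Fix a solution $x_1,\dots,x_n$.

**Groups.** A *cell* is a pair $(B,C)$, where $B$ is a block and $C$ is the vertex set of a component of $H[\{x_i:i\in B\}]$. If $B\ne[n]$, its *parent* is the cell $(B^\uparrow,C')$ with $C\subseteq C'$. If $|B|>1$, the vertex sets of its children partition $C$. The cells containing a given vertex form a chain.

Call $(B,C)$ *light* if $|C|\le r$ and $B\subseteq I(x)$ for all $x\in C$. Otherwise call it *heavy*. Cells with $|B|=1$ are light, and children of light cells are light. So the maximal light cells partition the vertices of the solution. Make each of them a group by ordering its vertices as in the solution. Conditions (V1) and (V2) hold.

For (V3), let an arc go from the group $(B,C)$ to a different group $(B',C')$. If the two blocks intersect, one contains the other. If $B'\subseteq B$, the arc joins a vertex of $C'$ to the component $C$ within $B$, so that vertex lies in $C$. This contradicts disjointness, and the case $B\subseteq B'$ is symmetric. The blocks are therefore disjoint. Since the arc goes forward in the solution, $B$ lies before $B'$.

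**Clusters.** We partition the groups into *clusters*. Each cluster will be connected in $H$, and will have a *root* vertex and an *anchor* position $p$ such that
$$p\in B_g^\uparrow\quad\text{for every group $g$ of the cluster.}\tag{1}$$

Process the heavy cells from the bottom up. After a heavy cell $(B,C)$ is processed, $C$ will be partitioned into clusters with anchors in $B$.

Suppose first that all children of $(B,C)$ are light. Call such a cell a *core*. Its children are groups, and we make them one cluster. There are two cases.

- If $|C|>r$, choose any root in $C$ and any anchor in $B$. Call this cluster *expensive*.
- Otherwise some $x\in C$ has $B\not\subseteq I(x)$. The intervals $B$ and $I(x)$ share the position of $x$, so $B$ contains an endpoint of $I(x)$. Take $x$ as the root and this endpoint as the anchor. Call this cluster *cheap*.

Suppose instead that $(B,C)$ has a heavy child. Its heavy children are already partitioned into clusters with anchors in $B$. Its light children are groups $g$ with $B_g^\uparrow=B$. Since $H[C]$ is connected, we can add these groups one at a time, each to a cluster adjacent to it. This preserves connectivity and (1).

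Finally, each group with block $[n]$ forms its own cheap cluster. Its root is any of its vertices $x$, and its anchor is $1=\min I(x)$.

Distinct cores are vertex-disjoint, because every proper descendant of a core is light. Hence there are at most $n/r$ expensive clusters.

**Walks.** In each cluster, take the closed tour around a spanning tree, starting at the root. Replace the first visit to each group $g$ by a closed tour around a spanning tree of that group. Call these $2|g|-1<2r$ consecutive entries the *stretch* of $g$. The stretches are disjoint, and all the tours together have at most $4n$ entries.

Concatenate the tours of the cheap clusters in the order of their (root, anchor) pairs in the endpoint list. Then append the tours of the expensive clusters. Insert a *break*:

- before every expensive cluster;
- between consecutive cheap clusters whose pairs are more than $d$ places apart;
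- between consecutive cheap clusters whose anchors lie in different slabs.

There are at most $n/r+n/\log n+K$ breaks. Between breaks, the sequence is a walk in $H^+$.

Cut at the breaks. Then cut greedily into segments of at most $R=4r$ entries, never splitting a stretch. Every segment that does not end at a break or at the end of the sequence has more than $2r$ entries. So the number of segments is at most
$$2n/r+n/r+n/\log n+K+1\le 5n/r.$$

Pad each segment to $R$ entries by repeating its last vertex. Give it the groups whose stretches it contains, and let $p$ be the anchor of the first cluster it meets. Every other cluster it meets is cheap and has its root on the segment. By (1), we obtain a piece. Discard the pieces without groups.

**Assignment to slabs.** All clusters meeting one segment have their anchors in the same slab. By (1), this slab contains the block of every fine group of the piece. Assign each piece that has a fine group to that slab. A slab receives at most $n/K$ such pieces, since each has a different solution vertex positioned in the slab. Distribute the remaining pieces, of which there are at most $n$, evenly among the slabs. ∎

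### 3.2 Checking (V1) one slab at a time

Coarse groups have few types, so we can afford to guess how many there are of each type. A *plan* specifies:

- integers $0\le t_j\le2n/K$ for $j\in[K]$, with $\sum_jt_j\le t$;
- states $q_0,\dots,q_K$ of $\mathcal A$, with $q_0$ initial and $q_K$ accepting;
- multisets $\eta_1,\dots,\eta_K$ of coarse types, with at most $n$ letters in total;
- multisets $\mu_1,\dots,\mu_K$ of words that can be obtained by *cutting* these types.

Cutting means the following. Each occurrence of a type $(B,a)$ in the multisets $\eta_j$ has its word $a$ split into consecutive, possibly empty parts, one for each slab in $B$ from left to right. The nonempty parts sent to $J_j$ form $\mu_j$.

All plans can be enumerated in time $2^{O(\sqrt n)}$ and polynomial space. Indeed, the $t_j$ and $q_j$ have $n^{O(K)}$ choices. There are at most $2Kn^{0.01}$ coarse types, so the $\eta_j$ have at most $(n+1)^{2K^2n^{0.01}}$ choices.

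To generate the cuts, process the blocks larger than a slab from the top down. At a block, choose for each word and each cut point how many copies are cut there, and pass the nonempty parts to the two halves of the block. This generates every cut, using at most $(n+1)^{K(r+1)n^{0.01}}$ choices.

Fix a plan. An *option* for slab $j$ is a sequence of $t_j$ pieces such that:

1. their groups are pairwise vertex-disjoint;
2. the types of their coarse groups form the multiset $\eta_j$;
3. their fine groups have blocks inside $J_j$;
4. the types of their fine groups, together with the pairs $(J_j,a)$ for $a\in\mu_j$, have a placement in $J_j$ spelling a word that can take $\mathcal A$ from $q_{j-1}$ to $q_j$.

The options of a slab can be enumerated by brute force in time $2^{O(n^{0.8}\log n)}$ and polynomial space.

A *witness* is a choice of one option for every slab. The number of witnesses is at most $|\mathcal P|^t\le2^E$, where
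$$E=\lceil t\log|\mathcal P|\rceil=O(n\lambda).$$
Call a witness *disjoint* if its groups satisfy (V2).

**Lemma 5.** A solution exists if and only if some plan has a disjoint witness whose groups satisfy (V3).

*Proof.* The groups of every witness satisfy (V1). To see this, combine the placements in the slabs. The parts of each coarse word occur in order and inside its block, and the states $q_j$ give an accepting run. This proves the "if" direction.

Conversely, take the pieces and their assignment from Lemma 4. These determine the $t_j$ and $\eta_j$. A placement as in (V1) determines the $\mu_j$, and an accepting run determines the $q_j$. For this plan, the pieces assigned to each slab form an option. ∎

## 4. Checking the arcs

### 4.1 Replacing comparisons by tokens

For a group $g$, the binary expansion of $\max B_g$ partitions $\{1,\dots,\max B_g\}$ into blocks of distinct levels. Let $X_\ell(g)$ be the one of level $\ell$, if it exists. Let $Y_\ell(g)$ be the block of level $\ell$ containing $\min B_g$. Then
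$$\min B_{g'}\le\max B_g\iff X_\ell(g)=Y_\ell(g')\text{ for some }\ell.\tag{2}$$

Choose independent uniform values $h(e,B)\in[Q]$ for all arcs $e$ and blocks $B$. A group $g$ *emits*:

- the *tail token* $(e,\ell,h(e,X_\ell(g)))$, for every arc $e$ with only its tail in $g$ and every $\ell$ for which $X_\ell(g)$ exists;
- the *head token* $(e,\ell,h(e,Y_\ell(g)))$, for every arc $e$ with only its head in $g$ and every $\ell$.

For a disjoint witness $w$, let $A(w)\subseteq\mathcal T$ be the set of tokens emitted both as a tail token and as a head token.

**Lemma 6.** Let $w$ be a disjoint witness. If $w$ violates (V3), then $A(w)\ne\emptyset$ for every $h$. If $w$ satisfies (V3), then $A(w)=\emptyset$ with probability at least $4^{-n/\log n}$.

*Proof.* The first statement follows from (2).

For the second, fix $(e,\ell)$. At most one tail token and one head token begin with this pair. If both exist, then by (2) they hash different blocks, so they coincide with probability $1/Q$. Different pairs $(e,\ell)$ use disjoint sets of random values. Hence $A(w)=\emptyset$ with probability at least $(1-1/Q)^{n_0}\ge4^{-n_0/Q}\ge4^{-n/\log n}$. ∎

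### 4.2 Using few tokens at a time

A witness may emit $n\cdot\mathrm{polylog}$ tokens, which is too many to send along wires. We use a probabilistic polynomial for OR, obtained by repeated subsampling as in [19, 20].

Put $s=E+n$. Choose $L=O(\lambda)$ with $2^L\ge6|\mathcal T|/s$. Independently of $h$, form a chain
$$\mathcal T=\mathcal T_0\supseteq\mathcal T_1\supseteq\dots\supseteq\mathcal T_L$$
by keeping each token independently with probability $1/2$ at each step. Set $\mathcal T_{L+1}=\emptyset$ and $\mathcal C_i=\mathcal T_i\setminus\mathcal T_{i+1}$. Call $F\subseteq\mathcal T$ *thin* if $|F\cap\mathcal C_i|\le s$ for all $0\le i\le L$. Define
$$Z=\sum_{w\text{ disjoint}}\ \sum_{\substack{F\subseteq A(w)\\F\text{ thin}}}(-1)^{|F|}.\tag{3}$$

**Lemma 7.** Fix a plan and $h$. With probability at least $1-(L+1)2^{-n}$, the number $Z$ equals the number of disjoint witnesses $w$ with $A(w)=\emptyset$.

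*Proof.* The inner sum in (3) factors as
$$\prod_{i=0}^L\ \sum_{\substack{F_i\subseteq A(w)\cap\mathcal C_i\\|F_i|\le s}}(-1)^{|F_i|}.$$
It equals $1$ if $A(w)=\emptyset$. It equals $0$ if $1\le|A(w)\cap\mathcal C_i|\le s$ for some $i$.

Fix $w$ with $A(w)\neq\emptyset$, and consider the last $i$ for which $A(w)$ meets $\mathcal T_i$. Then $A(w)\cap\mathcal C_i=A(w)\cap\mathcal T_i$. The inner sum therefore vanishes unless this set has more than $s$ elements.

For a fixed $i<L$, the probability that $A(w)$ has more than $s$ elements in $\mathcal T_i$ and none in $\mathcal T_{i+1}$ is at most $2^{-s}$. For $i=L$,
$$\Pr\big[|\mathcal T_L|>s\big]\le\binom{|\mathcal T|}{s}2^{-Ls}\le\left(\frac{3|\mathcal T|}{s2^L}\right)^s\le2^{-s}.$$
A union bound over the $L+1$ indices and the at most $2^E$ witnesses completes the proof. ∎

## 5. Routing along walks

To evaluate (3), the slabs must report their vertices and chosen tokens to nodes that check consistency. Addressing every item separately would cost $\Theta(\log n)$ bits per item.

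Instead we send whole walks and halve them repeatedly, much as in pointer jumping. The address of a half is cheap to describe relative to the whole. We transmit only the items that are present, a device also used in [12].

A *marked $k$-walk* is a $k$-walk in $\Gamma$ with a mark from $\{-1,0,1\}$ on each entry. Let $\Omega_k$ be the set of marked $k$-walks. At most $\Lambda^k$ of them have a prescribed vertex at a prescribed index, since $\Gamma$ is undirected. For a collection $W$ of marked walks, let $\mathrm{tot}_W(u)$ be the sum of the marks on all occurrences of $u$.

**Lemma 8 (routing).** Let $n\le T\le n\cdot\mathrm{polylog}$ and $P\le T$. Let $b_1,\dots,b_K\le n^{0.85}$ be nonnegative integers with $R\sum_jb_j\le T$. Suppose we are given, by descriptions of polynomial length:

- functions $\omega_j:\Omega_R^{b_j}\to\mathbb Z/2^P\mathbb Z$, computable in time $2^{O(n^{0.9})}$ and polynomial space;
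- polynomial-time functions $\varphi_u:\mathbb Z\to\{0,1\}$ for $u\in U$.

Then
$$\sum_{W=(W_1,\dots,W_K)}\ \prod_{j=1}^K\omega_j(W_j)\prod_{u\in U}\varphi_u(\mathrm{tot}_W(u)),\qquad W_j\in\Omega_R^{b_j},\tag{4}$$
can be computed in time $2^{O(T\lambda^2/\sqrt{\log n})}$ and polynomial space.

*Proof.* Partition $U$ into $\lceil n^{0.4}\rceil$ parts $U_a$, each of size at most $n^{0.6}\cdot\mathrm{polylog}$. Let $\Omega_{k,a}$ be the set of marked $k$-walks starting in $U_a$.

**Nodes and channels.** Create a source node for each $j\in[K]$. Create a node $(k,a)$ for each part $U_a$ and each $k\in\{R,R/2,\dots,1\}$. Join the nodes by *channels*, each of which has an alphabet.

- Each source has a channel to each $(R,a)$, with alphabet $\Omega_{R,a}$.
- Each $(2k,a)$ has a channel to each $(k,a')$. Its alphabet consists of the members of $\Omega_{k,a'}$ that are the first or second half of some member of $\Omega_{2k,a}$.

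There are $O(n^{0.8}\lambda)$ channels. The network is layered, and hence bipartite. A *message* on a channel is a multiset over its alphabet.

**Tables.**

- The entry of source $j$ is the sum of $\omega_j(W_j)$ over all $W_j$ whose walks, distributed by starting vertex, give exactly its outgoing messages.
- For $k>1$, the entry of $(k,a)$ is $1$ if its outgoing messages consist exactly of the halves of its incoming walks, distributed by starting vertex. Otherwise it is $0$.
- The entry of $(1,a)$ is the product over $u\in U_a$ of $\varphi_u$ applied to the total mark received at $u$.

A tuple $W$ determines all messages, and halving preserves the total mark at each vertex. So the sum over all messages of the product of the entries equals (4).

**Encoding messages as bits.** Enumerate the sizes $m_\gamma$ of the messages on all channels $\gamma$. We need only consider choices in which the sizes entering layer $k$ sum to $(R/k)\sum_jb_j\le T/k$. There are $2^{O(n^{0.8}\lambda\log n)}$ choices. We build one network for each choice and add the values.

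A channel with alphabet size $\alpha_\gamma$ has at most $\binom{\alpha_\gamma+m_\gamma}{m_\gamma}$ messages of size $m_\gamma$. Replace it by $\lceil\log\binom{\alpha_\gamma+m_\gamma}{m_\gamma}\rceil$ wires carrying the lexicographic index of the message. Unused indices give table entry zero.

**Number of wires.** Let $S_k$ be the sum of the alphabet sizes of the channels entering layer $k$. Then
$$S_R\le K|U|\Lambda^R,\qquad S_k\le2|\Omega_{2k}|\le2|U|\Lambda^{2k}\quad(k<R).$$
By Vandermonde's identity, the product of the binomial coefficients of these channels is at most $\binom{S_k+\lfloor T/k\rfloor}{\lfloor T/k\rfloor}$. Apart from rounding, they therefore use at most
$$\frac Tk\log\!\left(3\Big(1+\frac{kS_k}{T}\Big)\right)$$
wires.

For $k<R$ the logarithm is $O(k\lambda)$, because $|U|/T$ and $\Lambda$ are at most polylog. For $k=R$ it is $O(\log n)=O(R\lambda)$. Each layer thus needs $O(T\lambda)$ wires. There are $O(\lambda)$ layers, and rounding adds at most one wire per channel. The total is $O(T\lambda^2)$.

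**Degrees.** A channel has at most $1+O(\min(\alpha_\gamma,m_\gamma)\log n)$ wires, and a node has $O(n^{0.4})$ channels. A source sends $b_j$ walks, so its degree is $O(n^{0.85}\log n)$.

At a node $(k,a)$, we bound the sums of the alphabet sizes:

- on outgoing channels, the sum is at most $2|U_a|\Lambda^k$;
- on incoming channels with $k=R$, it is at most $K|U_a|\Lambda^R$;
- on incoming channels with $k<R$, it is at most $2|U_a|\Lambda^{2k}$. This counts the marked $2k$-walks whose first or $(k+1)$-st vertex lies in $U_a$.

Each sum is at most $n^{0.81}\cdot\mathrm{polylog}$. Thus all degrees are at most $n^{0.9}$.

Every table entry can be computed by enumeration in time $2^{O(n^{0.9})}$ and polynomial space. Apply the Contraction Theorem with $N=\lceil T\lambda^2\rceil\ge n$. ∎

## 6. Proof of Theorem 2

**Lemma 9.** Given a plan, $h$, and the sets $\mathcal C_i$, one can compute $Z\bmod 2^{E+1}$ in time $2^{O(n\lambda^4/\sqrt{\log n})}$ and polynomial space.

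*Proof.* An *extended option* for slab $j$ consists of an option, a subset $F_j^+$ of the tail tokens it emits, and a subset $F_j^-$ of the head tokens it emits. Let $V_j$ be the set of vertices in its groups. Give the extended option the weight $(-1)^{|F_j^+|}$ and the vector
$$\mathbf 1_{V_j}+\mathbf 1_{F_j^+}-\mathbf 1_{F_j^-}\in\mathbb Z^U.$$
Call a tuple of extended options, one per slab, *consistent* if the sum of their vectors is at most $1$ at every vertex of $V$ and is $0$ at every token.

The condition on $V$ says that the underlying witness $w$ is disjoint. In that case each token is emitted at most once as a tail token and at most once as a head token. The condition on tokens then says that $\bigcup_jF_j^+=\bigcup_jF_j^-$. This common set $F$ is a subset of $A(w)$. Conversely, a disjoint witness $w$ and a set $F\subseteq A(w)$ determine exactly one consistent tuple. The product of its weights is $(-1)^{|F|}$.

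To enforce that $F$ is thin, enumerate the numbers $f_{j,i}^\pm=|F_j^\pm\cap\mathcal C_i|$, subject to $\sum_jf_{j,i}^\pm\le s$ for each $i$ and each sign. There are $n^{O(K\lambda)}$ choices. It suffices to compute the total weight of the consistent tuples for each choice.

Fix a choice, and put $f_j=\sum_i(f_{j,i}^++f_{j,i}^-)$. An option has at most $t_jR$ vertices, and each is adjacent in $\Gamma$ to at most $\Lambda$ tokens. So we may assume $f_j\le t_jR\Lambda\le n^{0.8}\cdot\mathrm{polylog}$.

We now represent the vector of an extended option by marked walks, using a fixed deterministic rule.

1. In the walk of each piece, mark the first occurrence of each vertex of that piece's groups with $1$. Mark all other entries with $0$.
2. Each chosen tail or head token $\tau$ is adjacent to the corresponding end $v$ of its arc, which lies in the emitting group. After the occurrence of $v$ marked $1$, insert the detour $\tau,v$. Mark $\tau$ with $+1$ for a tail token and $-1$ for a head token. Mark the new copy of $v$ with $0$.
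3. Cut the resulting walks into marked $R$-walks, padding with repeated vertices marked $0$.

A piece with $k$ chosen tokens gives at most $2+2k/R$ walks. Add walks with all marks $0$ until slab $j$ has exactly $b_j=2t_j+\lceil2f_j/R\rceil$ walks. Then $b_j\le n^{0.85}$, and
$$R\sum_jb_j\le2Rt+4s(L+1)+KR=O(n\lambda^2).$$

Let $\omega_j(W_j)$ be the total weight of the extended options that have the prescribed numbers $f^\pm_{j,i}$ and are represented by $W_j$. It can be computed by enumeration in time $2^{n^{0.8}\cdot\mathrm{polylog}}$ and polynomial space. Let $\varphi_u$ test "at most $1$" for $u\in V$, and "equal to $0$" for $u\in\mathcal T$.

Now (4) is the required total weight. Apply Lemma 8 with $T=\Theta(n\lambda^2)$ and $P=E+1$. ∎

**The algorithm.** For each instance from Lemma 3 and each of its plans, perform $\lceil n4^{n/\log n}\rceil$ independent trials. In a trial, choose $h$ and the sets $\mathcal T_i$, and compute $Z\bmod2^{E+1}$ by Lemma 9. Accept if some result is nonzero.

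There are $2^{O(n/\log n)}$ trials in all, so the time and space bounds hold.

By Lemma 7 and a union bound, with probability $1-2^{-\Omega(n)}$ the value $Z$ in every trial counts the disjoint witnesses with $A(w)=\emptyset$. This count lies in $[0,2^E]$, so it is nonzero exactly when its residue is nonzero.

If there is no solution, all these counts are zero by Lemmas 5 and 6. If there is a solution, some instance and plan have a disjoint witness satisfying (V3). By Lemma 6, that witness has $A(w)=\emptyset$ in at least one trial, except with probability at most $\exp(-n)$. This proves Theorem 2. ∎

## 7. Proof of Theorem 1

In each case we solve the decision problem and try all polynomially many thresholds. All intervals $I(x)$ are unrestricted.

### Bandwidth

We may assume that the graph $G$ is connected. We decide whether its bandwidth is at most $b\ge1$.

**Case $b>n/\log^3n$.** We use the reordering of positions from [2]. Write each position $p\in\{0,\dots,n-1\}$ as $(b+1)a+k$ with $0\le k\le b$, and call $a$ its *segment*. There are at most $\log^3n+1$ segments. List the positions in lexicographic order of $(k,a)$. Then:

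- two positions in the same segment are at distance at most $b$;
- two positions whose segments differ by at least two are at distance more than $b$;
- positions in segments $a$ and $a+1$ are at distance at most $b$ exactly when the one in segment $a+1$ is listed first.

Let $D$ have a vertex $(v,a)$ with label $a$ for each $v\in V(G)$ and each segment $a$. Join distinct copies of the same vertex $v$ by arcs in both directions. For each ordered pair $(u,v)$ of adjacent vertices of $G$, add the arcs $(u,a+1)\to(v,a)$. Also join $(u,a)$ and $(v,a')$ in both directions whenever $|a-a'|\ge2$. Let $\mathcal A$ accept only the word formed by the segments of the listed positions.

A solution of length $n$ cannot contain both ends of a 2-cycle, so it contains exactly one copy of each vertex of $G$. Put its $i$-th vertex at the $i$-th listed position. By the three observations above, solutions correspond exactly to orderings of bandwidth at most $b$. Apply Theorem 2.

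**Case $b\le n/\log^3n$.** We combine Saxe's sliding-window states [21] with Savitch's recursion. A state records a prefix set $S$ of the ordering and the sequence $X$ of its last $\min(b,|S|)$ vertices. A transition appends a vertex $v\notin S$ with $N(v)\cap S\subseteq X$. Sequences of $n$ transitions from the empty state are exactly the orderings of bandwidth at most $b$.

In such an ordering, $S\setminus X$ is a union of components of $G-X$. There are at most $2b$ of these components, because $G$ is connected and $X$ has at most $2b$ neighbours outside itself. It therefore suffices to consider $(n+1)^b4^b$ states, which can be enumerated in polynomial space.

Test reachability by guessing the middle state and recursing on both halves. This takes time $2^{O(b\log^2n)}\le2^{O(n/\log n)}$ and polynomial space.

### Directed Feedback Vertex Set

Vertices with loops must be deleted, so remove them first. To test a budget $k$ on a loopless $n$-vertex digraph, add $k$ isolated vertices. Use a one-letter alphabet and an automaton that accepts every word.

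A solution of length $n$ exists exactly when the original digraph has an induced acyclic subgraph on at least $n-k$ vertices.

### Pathwidth and interval completion

For each vertex $v$, create two vertices $v^+$ and $v^-$ of $D$, with labels $+$ and $-$. Add the arc $u^+\to v^-$ whenever $u=v$ or $u$ and $v$ are adjacent. Orderings of all $2n$ vertices that respect the arcs are exactly the interval models, with distinct endpoints, of interval supergraphs of $G$.

The automaton maintains the number of open intervals. The pathwidth is at most $k$ exactly when this number can be kept at most $k+1$.

The number of edges of the supergraph is the sum of this counter just before each $+$. An automaton with $O(n^3)$ states can bound this sum, which solves interval completion.

In a directed path decomposition, each vertex again occupies an interval of bags. For each arc $u\to v$, some bag containing $u$ must come no later than some bag containing $v$. So for directed pathwidth, add $u^+\to v^-$ only when $u=v$ or $u\to v$ is an arc.

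### Scheduling

Suppose there are $m\le n$ machines and the target makespan is $k\le n$. For each job $j$, create vertices $j^+$ and $j^-$ with labels $+$ and $-$, and the arc $j^+\to j^-$. Add $i^-\to j^+$ whenever job $i$ must precede job $j$. Let the automaton accept the words
$$+^{a_1}-^{a_1}\cdots+^{a_k}-^{a_k},\qquad0\le a_i\le m.$$
Polynomially many states suffice.

Consider a solution of length $2n$, and call each factor $+^{a_i}-^{a_i}$ a round. At the end of a round, equally many jobs have started and finished. Hence every job starts and finishes in the same round, and an arc $i^-\to j^+$ forces $j$ into a later round than $i$. The rounds thus form a feasible schedule.

Conversely, every schedule of makespan at most $k$ gives such a solution. This completes the proof of Theorem 1. ∎
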